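\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks
\title{Large deviations of the stationary height of randomly forced
Burgers and KPZ equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the Large Deviation Principle for the height difference between
two distant points in the long term state of the KPZ equation with
spatially smooth noise and of the Burgers equation with random kicks.
The dimension and the strength of the forcing are arbitrary, and no
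solvability is assumed. The rate function is given by an explicit
formula in terms of the moment Lyapunov exponents. The proof combines an
exponential estimate on the loss of memory with the solution of a
control problem for a single path.
\end{abstract}

\section{Introduction and summary}

E, Khanin, Mazel and Sinai \cite{EKMS} constructed the invariant measure
of the randomly forced Burgers equation on a circle from minimisers that
extend into the infinite past. On the line, stationary solutions were
obtained by Bakhtin, Cator and Khanin \cite{BCK}, Bakhtin \cite{B},
Bakhtin and Li \cite{BL}, and Dunlap, Graham and Ryzhik \cite{DGR}; see
also Li \cite{Li}. The potential $h$ of the solution with zero mean
velocity, which is the KPZ height, is $o(|x|)$. Its law at large
distances is well understood in solvable cases: for space--time white
noise it is that of Brownian motion \cite{BG}. For general forcing,
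Bakhtin and Khanin \cite[Conjecture 3]{BK} conjectured a central limit
theorem, and a Brownian limit has lately been reported in non-solvable
last passage percolation, see the account in \cite{KSZ}. The large
deviation question was raised by Ganesh, O'Connell and Prabhakar
\cite{GOP} for the fixed points of a queue, which are lattice
counterparts of stationary solutions. For the Burgers and KPZ equations
with spatially regular forcing, to our knowledge, neither the existence
of a rate function for $(h(x)-h(0))/|x|$ nor a formula for it has been
known.

We obtain both, in every dimension, with or without viscosity. The
formula shows that the spatial tails of the stationary height and the
upper tail of its growth in time determine each other. For the KPZ
equation with smooth noise the rate function grows cubically, so the
stationary height is not Gaussian on this scale.

Several ingredients of the proof have precedents. Passing from a finite
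horizon to the long term distribution at the price of an error that is
exponentially small in the horizon is a technique used by Puhalskii
\cite{Puh} for queueing networks. There the error is controlled by
geometric ergodicity. Here we control it by a version of Newman's
straightness argument \cite{New}, cf.\ \cite{BCK,BL}. That upper
deviations are produced by favourable noise along paths is known for the
solvable models from Lin and Tsai \cite{LT} and Das, Dauvergne and
Vir\'ag \cite{DDV}. The estimates in the appendix adapt standard
arguments for directed polymers, cf.\ \cite{AZ,BA}. What is new is the
reduction of the stationary problem to a single path, and the matching
bounds of Lemmas \ref{le:upper} and \ref{le:lower} which solve it.

\section{The setup and main result}

Let $d\ge1$, $Q=[0,1]^d$ and $\kappa\in\{0,1\}$. For a function $f$ on a
Borel subset $A$ of a Euclidean space, we write
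\[
\oint_A f=\log\int_Ae^{f}\quad\text{if }\kappa=1,\qquad
\oint_A f=\sup_Af\quad\text{if }\kappa=0,
\]
and omit $A$ when it is the whole space. Let $\xi_0,\xi_1,\ldots$ be
i.i.d.\ random continuous functions on $\R^d\times\R^d$, which we call
layers. We assume that
\begin{enumerate}
\item $\xi_0(\cdot+u,\cdot+w)$ is distributed as $\xi_0$, for all
$u,w\in\R^d$;
\item $\E\exp(\lambda\sup_{Q\times Q}|\xi_0|)<\infty$, for all
$\lambda>0$;
\item the law of $\xi_0$ is mixing under the shifts
$\xi_0\mapsto\xi_0(\cdot+u,\cdot+u)$, as $|u|\to\infty$.
\end{enumerate}
For integers $0\le j<k$, let
\[
G_{j,k}(x,y)=\oint\sum_{i=j}^{k-1}\Bigl(\xi_i(\eta_i,\eta_{i+1})
-\frac{|\eta_{i+1}-\eta_i|^2}{2}\Bigr)d\eta_{j+1}\cdots d\eta_{k-1},
\]
where $\eta_j=x$ and $\eta_k=y$. The initial condition $\varphi$ is a
random continuous function, independent of the layers, such that
$\varphi(y)/|y|\to0$ a.s.\ as $|y|\to\infty$. The height after $T$ steps
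is
\begin{equation}\label{eq:h}
h_T(x)=\oint\bigl(G_{0,T}(x,y)+\varphi(y)\bigr)dy .
\end{equation}
The layers are thus numbered backwards from the time of observation. By
conditions 1 and 2 they grow sublinearly, so $G_{j,k}$ and $h_T$ are
finite and continuous. We call $\varphi$ stationary if $h_T-h_T(0)$ is
distributed as $\varphi-\varphi(0)$ for all $T$.

Two equations are of this form. The first is
\begin{equation}\label{eq:kick}
\partial_th=\frac\kappa2\Delta h+\frac12|\nabla h|^2
+\sum_kF_k(x)\delta(t-k),
\end{equation}
for which $-\nabla h$ solves the kicked Burgers equation. Here the $F_k$
are i.i.d.\ continuous stationary mixing fields such that $\sup_Q|F_0|$
has all exponential moments. If $h$ is observed just before a kick, then
\eqref{eq:h} holds with $\xi_k(x,y)=F_k(y)$, up to a constant and a
renumbering of the kicks. The second is the KPZ equation
\begin{equation}\label{eq:kpz}
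\partial_th=\frac12\Delta h+\frac12|\nabla h|^2+\rho*\dot W,
\end{equation}
where $\dot W$ is space--time white noise and $\rho\ne0$ is a smooth even
function of $x$ with compact support, see Lemma \ref{le:kpz}. For $d=1$,
stationary initial conditions are provided by \cite{B,BL} for
\eqref{eq:kick}, under the hypotheses on $F_k$ made there, and by
\cite{DGR} for \eqref{eq:kpz}. We do not need their existence.

The free energy and the centred moment Lyapunov exponents are
\[
g=\lim_{m\to\infty}\frac{\E G_{0,m}(0,0)}m,\qquad
\gamma(\lambda)=\lim_{m\to\infty}\frac1m\log\E e^{\lambda G_{0,m}(0,0)}
-\lambda g,\quad\lambda\ge0 .
\]
By Lemma \ref{le:mom} below, the limits exist, $\gamma$ is finite, convex
and nondecreasing, and $0\le\gamma(\lambda)\le C\lambda^{3/2}$ near zero.
Hence we may define, for real $\lambda$ and $a$,
\begin{equation}\label{eq:I}
\Lambda(\lambda)=|\lambda|\int_0^{|\lambda|}
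\frac{\sqrt{2\gamma'(t)}}{t}\,dt,\qquad
I(a)=\sup_{\lambda\in\R}\bigl(\lambda a-\Lambda(\lambda)\bigr).
\end{equation}
For $\lambda>0$, the derivative
$\Lambda'(\lambda)=\sqrt{2\gamma'(\lambda)}+\Lambda(\lambda)/\lambda$ is
nondecreasing, so $\Lambda$ is convex. If $\gamma\equiv0$, then
$I(a)=\infty$ for $a\neq0$. Otherwise, $\Lambda'$ goes from $0$ to
$\infty$, so $I$ is finite, even, continuous and strictly increasing on
$[0,\infty)$. In that case, every $a>0$ has a representation
\begin{equation}\label{eq:par}
a=v+\frac{\Lambda(\lambda)}\lambda\quad\text{with }\lambda,v>0,\
\frac{v^2}2\in\partial\gamma(\lambda),\qquad\text{and }I(a)=\lambda v .
\end{equation}

Let $\overline P(a,x)$ and $\underline P(a,x)$ denote the upper and lower
limits of $\bP(h_T(x)-h_T(0)\ge a|x|)$ as $T\to\infty$.

\begin{theorem}\label{th:main}
For every $a>0$,
\[
\lim_{|x|\to\infty}\frac{\log\overline P(a,x)}{|x|}
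=\lim_{|x|\to\infty}\frac{\log\underline P(a,x)}{|x|}=-I(a),
\]
and the same is true with $h_T(0)-h_T(x)$ in place of $h_T(x)-h_T(0)$.
If $\varphi$ is stationary, then $(\varphi(x)-\varphi(0))/|x|$ obeys the
Large Deviation Principle in $\R$, as $|x|\to\infty$, with speed $|x|$
and rate function $I$.
\end{theorem}

\begin{corollary}\label{co}
The function $I$ determines $\gamma$ through
$2\gamma'(\lambda)=(\Lambda'(\lambda)-\Lambda(\lambda)/\lambda)^2$.
Moreover,
\begin{enumerate}
\item[(a)] $I(a)/a\to\sup\{\lambda\ge0:\gamma(\lambda)=0\}$, as
$a\downarrow0$;
\item[(b)] given $\sigma>0$, $I(a)\sim a^2/(2\sigma^2)$ as $a\downarrow0$
if and only if $\gamma(\lambda)\sim\sigma^4\lambda^3/24$ as
$\lambda\downarrow0$;
\item[(c)] for equation \eqref{eq:kpz},
$I(a)\sim a^3/(54\|\rho\|_2^2)$, as $a\to\infty$.
\end{enumerate}
\end{corollary}

\begin{remark}
For space--time white noise in $d=1$, one has
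$\gamma(\lambda)=\lambda^3/24$, see \cite{DT}. Then \eqref{eq:I} gives
$I(a)=a^2/2$, in agreement with the invariance of Brownian motion.
\end{remark}

\begin{remark}
Any viscosity $\kappa>0$ is reduced to $\kappa=1$ on replacing $(h,x)$
with $(h/\kappa,x/\sqrt\kappa)$, and \eqref{eq:I} is invariant under this
change. The theorem concerns one increment, not the whole profile. It
uses the shear invariance in condition 1, which lattice models lack, so
it does not address the specific conjecture of \cite{GOP}.
\end{remark}

\section{Path weights and the proof of Theorem \ref{th:main}}

On subtracting $g$ from the layers, we assume that $g=0$. The letters $C$
and $c$ stand for positive constants which may change from line to line.
Let
\[
X_{j,k}(x,y)=G_{j,k}(x,y)+\frac{|x-y|^2}{2(k-j)},\qquad
M_m^+=\sup_{Q\times Q}X_{0,m},\quad M_m^-=\inf_{Q\times Q}X_{0,m}.
\]
If $u_i$ is affine in $i$, then the substitution
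$\eta_i\mapsto\eta_i+u_i$ shows that $X_{j,k}(\cdot+u_j,\cdot+u_k)$ is
the field $X_{j,k}$ built from the layers
$\xi_i(\cdot+u_i,\cdot+u_{i+1})$. We call this transformation a shear. It
preserves the law, so $X_{j,k}$ is a stationary field on $\R^{2d}$. The
following estimates are proved in the appendix.

\begin{lemma}\label{le:mom}
The limits $g$ and $\gamma$ exist, and $\gamma$ is finite, nonnegative,
convex and nondecreasing. With $g=0$, the following holds.
\begin{enumerate}
\item[(i)] $m^{-1}\log\E e^{\lambda M_m^\pm}\to\gamma(\lambda)$, for
$\lambda\ge0$.
\item[(ii)] $\limsup_mm^{-1}\log\E e^{-\lambda M_m^-}\le0$, for
$\lambda>0$.
\item[(iii)] For all small $\lambda>0$ and all $m\ge\lambda^{-2}$,
$\gamma(\lambda)\le C\lambda^{3/2}$ and
$\E e^{\pm\lambda M^\pm_m}\le C\exp(C\lambda^{3/2}m)$.
\item[(iv)] Let $\ell>0$, $r\in\partial\gamma(\ell)$,
$J(r)=\ell r-\gamma(\ell)$ and $\eps>0$. Then
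$\bP(M_m^-\ge(r-\eps)m)\ge e^{-m(J(r)+\eps)}$ for all large multiples $m$
of a suitable integer.
\end{enumerate}
\end{lemma}

Note that $J(r)=\sup_{\lambda\ge0}(\lambda r-\gamma(\lambda))$. With
$m=k-j$, let
\[
U^\pm_{j,k}=\sup_{x,y}\Bigl(\pm X_{j,k}(x,y)-\frac{|x|+|y|}{m}\Bigr).
\]
Summing over pairs of unit cubes gives
$\E e^{\lambda U^\pm_{j,k}}\le
Ce^{C\lambda}(1+m/\lambda)^{2d}\,\E e^{\pm\lambda M_m^\pm}$. Therefore,
for every $\lambda>0$, as $m\to\infty$,
\begin{equation}\label{eq:U}
\E e^{\lambda U^+_{j,k}}\le e^{m\gamma(\lambda)+o(m)},\qquad
\E e^{\lambda U^-_{j,k}}\le e^{o(m)} .
\end{equation}
Taking $\lambda=c\eps^2$ in (iii), we also obtain
\begin{equation}\label{eq:Utail}
\bP(U^\pm_{j,k}\ge\eps m)\le Cm^{3d}e^{-c\eps^3m},\qquad
0<\eps\le1,\quad m\ge C\eps^{-4}.
\end{equation}
Given a block length $m$ and $u,w\in\Z^d$, let $Y_i(u,w)$ be the supremum
of $X_{im,(i+1)m}$ over $(u+Q)\times(w+Q)$. It is distributed as $M_m^+$.
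For $0<\theta\le1$ and $y\in u_N+Q$, decomposing paths by the cubes that
they visit at times $im$ gives
\begin{equation}\label{eq:cg}
e^{\theta G_{0,Nm}(0,y)}\le\sum_{u_1,\ldots,u_{N-1}}
\exp\Bigl(\theta\sum_{i<N}\Bigl(Y_i(u_i,u_{i+1})
-\frac{(|u_{i+1}-u_i|-\sqrt d)_+^2}{2m}\Bigr)\Bigr),
\end{equation}
where $u_0=0$ and the $u_i$ range over $\Z^d$.

For a set $A$ of paths $(\eta_0,\ldots,\eta_T)$ with $\eta_0=x$, let
$h_T(x;A)$ be defined as $h_T(x)$, using only the paths in $A$. Let
$\pi_x(A)=\exp(h_T(x;A)-h_T(x))$. This is the polymer measure if
$\kappa=1$ and an idempotent probability if $\kappa=0$. In both cases,
$\pi_x$ is subadditive and has total mass one. For $k\le T$, we have
$h_T(x)=\oint(G_{0,k}(x,z)+H_k(z))dz$, where $H_k$ does not depend on
$x$. Let $B=h_T(x)-h_T(0)$ and, for $0<j<k\le T$,
\[
D_{j,k}(y,z)=G_{0,j}(x,y)+G_{j,k}(y,z)-G_{0,k}(x,z).
\]
The representation of $h_T$ through $H_k$ implies that
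\begin{gather}
\pi_x\bigl((\eta_j,\eta_k)\in A\bigr)\le
\sup_z\exp\oint_{\{y:(y,z)\in A\}}D_{j,k}(y,z)\,dy,\label{eq:P1}\\
\pi_x\bigl(G_{0,k}(x,\eta_k)-G_{0,k}(0,\eta_k)\le B-t\bigr)\le e^{-t}.
\label{eq:P2}
\end{gather}
We will repeatedly use the identity
\begin{equation}\label{eq:quad}
\frac{|y|^2}{2j}+\frac{|z-y|^2}{2(k-j)}-\frac{|z|^2}{2k}
=\frac{jk}{2(k-j)}\Bigl|\frac yj-\frac zk\Bigr|^2 .
\end{equation}

Let $p_j=(\eta_j-x)/j$. Suppose that $k\le C_0\min(j,k-j)$, $|x|\le k$
and $|p_k|\le1$. By \eqref{eq:quad}, with $C$ depending on $C_0$,
\[
D_{j,k}(\eta_j,\eta_k)\le U^+_{0,j}+U^+_{j,k}+U^-_{0,k}
+C(1+|p_j-p_k|)-\frac j2|p_j-p_k|^2 .
\]
Here $C|p_j-p_k|\le j|p_j-p_k|^2/8+2C^2$. By \eqref{eq:P1}, for $t>0$,
\begin{equation}\label{eq:str}
\pi_x(|p_k|\le1,\ |p_j-p_k|>t)\le Cj^{d/2}e^{-jt^2/8}
\quad\text{if }U^+_{0,j}+U^+_{j,k}+U^-_{0,k}\le\frac{jt^2}8 .
\end{equation}

The next lemma is the only place where $\varphi$ enters.

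\begin{lemma}\label{le:forget}
Given $\delta\in(0,1)$, there exist $c_\delta>0$ and $L_\delta$, which do
not depend on $\varphi$, such that, for $L\ge L_\delta$ and $|x|\le L$,
\[
\limsup_{T\to\infty}\bP\bigl(\pi_x(|p_L|>\delta)>1/4\bigr)
\le e^{-c_\delta L}.
\]
\end{lemma}

\begin{proof}
We have $|\varphi(y)|\le C_\varphi+\delta|y|/16$, with a finite random
$C_\varphi$. Restricting the endpoint to $x+Q$ gives
$h_T(x)\ge-U^-_{0,T}-C'$, where $C'$ is random but does not depend on
$T$. For large $T$,
\[
h_T(x;|p_T|>\delta/2)\le U^+_{0,T}+C'
+\oint_{|y-x|>\delta T/2}\Bigl(-\frac{|y-x|^2}{4T}\Bigr)dy
\le U^+_{0,T}+C'-\frac{\delta^2T}{40}.
\]
By \eqref{eq:Utail}, $\pi_x(|p_T|>\delta/2)\to0$ in probability as
$T\to\infty$.

Let $2^NL\le T<2^{N+1}L$, $t_i=2^iL$ for $i<N$, and $t_N=T$. Let
$\delta_i=c\delta2^{-i/16}$, with $c$ such that
$\sum_{i\ge0}\delta_i=\delta/2$. If $|p_T|\le\delta/2$ and
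$|p_L|>\delta$, then $|p_{t_i}-p_{t_{i+1}}|>\delta_i$ for some $i$. For
the greatest such $i$, we have $|p_{t_{i+1}}|\le1$. We apply
\eqref{eq:str} with $j=t_i$, $k=t_{i+1}$, $t=\delta_i$ and $C_0=4$. By
\eqref{eq:Utail} with $\eps=\delta_i^2/96$, for large $L$ the probability
that its hypothesis fails for some $i$ is at most
\[
\sum_{i\ge0}C(2^iL)^{3d}\exp(-c\delta^62^{5i/8}L)\le e^{-c_\delta L}.
\]
Off this event, for large $L$,
\[
\pi_x(|p_T|\le\delta/2,\ |p_L|>\delta)\le
\sum_{i<N}Ct_i^{d/2}e^{-t_i\delta_i^2/8}\le\frac18 .\qedhere
\]
\end{proof}

From now on, $n=|x|$. The upper bound rests on the observation that the
origin can join the path from $x$ at any time. Each joining time gives a
bound on $B$, and we take a weighted average of those bounds.

\begin{lemma}\label{le:upper}
Let $\delta\in(0,1)$, $0<s_1<\cdots<s_N=K$ with $K\ge1/\delta$, and
$\lambda=\ell_1\ge\cdots\ge\ell_N>0$. Then
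\[
\limsup_{n\to\infty}\frac{\log\overline P(a,x)}n\le
\max\{-c_\delta K,\ \Psi-\lambda(a-2\delta)\},
\]
where
\[
\Psi=s_1\gamma(\lambda)-\frac\lambda{2s_1}+\sum_{i=2}^N
\int_{s_{i-1}}^{s_i}\Bigl(\gamma(\ell_i)
+\frac{\lambda^2}{2\ell_is^2}\Bigr)ds .
\]
\end{lemma}

\begin{proof}
Constants in this proof may depend on the $s_i$ and $\ell_i$. Let
$k_0=0$, $k_i=\lceil s_in\rceil$, $L=k_N$ and $\eps>0$. We work on the
event where
\begin{itemize}
\item $\pi_x(|p_L|>\delta)\le1/4$;
\item $U^-_{0,k_i}\le\eps n$ for $1\le i\le N$;
\item the hypothesis of \eqref{eq:str} holds with $j=k_i$, $k=L$ and
$t=\sqrt n$, for $1\le i<N$.
\end{itemize}
The first requirement is covered by Lemma \ref{le:forget}. By
\eqref{eq:U}, the other two fail with probability superexponentially
small in $n$.

On this event, for large $n$, the paths with $|p_L|\le\delta$ and
$\max_i|\eta_{k_i}|\le Cn^{3/2}$ have $\pi_x$-weight at least $1/2$, by
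\eqref{eq:str}. By \eqref{eq:P1} and \eqref{eq:P2}, those of them for
which, for some $i$,
\[
D_{k_{i-1},k_i}(\eta_{k_{i-1}},\eta_{k_i})\le-2d\log n\quad\text{or}\quad
G_{0,k_i}(x,\eta_{k_i})-G_{0,k_i}(0,\eta_{k_i})\le B-2d\log n
\]
have weight $O(n^{-d/2})$, the first inequality being considered for
$i\ge2$. Hence some path avoids all these inequalities. We put
$y_i=\eta_{k_i}$ and $q_i=y_i/k_i$ for this path, so that $y_0=x$ and
$|q_N|\le2\delta$. For every $i\ge1$,
\begin{align}
B&\le\sum_{j\le i}G_{k_{j-1},k_j}(y_{j-1},y_j)-G_{0,k_i}(0,y_i)
+O(\log n)\notag\\
&\le\sum_{j\le i}U^+_{k_{j-1},k_j}+E_i+\eps n+O(\sqrt n),\label{eq:Bi}
\end{align}
where
\[
E_i=\frac{|y_i|^2}{2k_i}-\sum_{j\le i}
\frac{|y_j-y_{j-1}|^2}{2(k_j-k_{j-1})}.
\]
We have $E_1=x\cdot q_1-n^2/(2k_1)$. By \eqref{eq:quad}, for $i\ge2$,
$E_i-E_{i-1}=-|q_i-q_{i-1}|^2/(2\sigma_i)$, where
$\sigma_i=1/k_{i-1}-1/k_i$. Put $\ell_{N+1}=0$. Since
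$|q_1|\le2\delta+\sum_{i\ge2}|q_i-q_{i-1}|$, summation by parts gives
\begin{align*}
\sum_{i=1}^N(\ell_i-\ell_{i+1})E_i
&\le2\lambda\delta n-\frac{\lambda n^2}{2k_1}+\sum_{i=2}^N
\Bigl(\lambda n|q_i-q_{i-1}|
-\frac{\ell_i|q_i-q_{i-1}|^2}{2\sigma_i}\Bigr)\\
&\le2\lambda\delta n-\frac{\lambda n^2}{2k_1}
+\sum_{i=2}^N\frac{\lambda^2n^2\sigma_i}{2\ell_i}.
\end{align*}
Multiplying \eqref{eq:Bi} by $\ell_i-\ell_{i+1}$ and summing, we obtain
\[
\lambda B\le\sum_{i=1}^N\ell_iU^+_{k_{i-1},k_i}
+n\Bigl(\lambda(2\delta+\eps)-\frac\lambda{2s_1}+\sum_{i=2}^N
\int_{s_{i-1}}^{s_i}\frac{\lambda^2\,ds}{2\ell_is^2}\Bigr)+O(\sqrt n).
\]
The variables $U^+_{k_{i-1},k_i}$ are independent. It remains to apply
the exponential Chebyshev inequality with \eqref{eq:U} and to let
$\eps\to0$.
\end{proof}

For the lower bound, we make the noise favourable along a curved path
from $x$. The path is chosen so that the origin gains nothing by joining
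it.

\begin{lemma}\label{le:lower}
Let $0<s_1<S$. Let $\hat v$ be a positive step function on $[0,S)$ which
equals $1/s_1$ on $[0,s_1)$. Suppose that each value of $r=\hat v^2/2$
belongs to $\partial\gamma(\ell)$ for some $\ell>0$. If
$a<\hat a:=\int_{s_1}^S\hat v(s)\,ds/s$, then
\[
\liminf_{n\to\infty}\frac{\log\underline P(a,x)}n\ge-\int_0^SJ(r(s))\,ds.
\]
\end{lemma}

\begin{proof}
Let $r(s)=0$ for $s\ge S$. Let $f(s)=1/s$ on $(0,s_1)$, $f=\hat v$ on
$[s_1,S)$ and $f=0$ afterwards. We define
$\psi(s)=s\int_s^\infty f(t)\,dt/t$. This function is Lipschitz, equals
$1+(\hat a-1/s_1)s$ on $[0,s_1]$, and vanishes on $[S,\infty)$. Since
$\psi'-\psi/s=-f$ and $(\psi^2/s)'=\psi'^2-(\psi'-\psi/s)^2$, we have
\begin{equation}\label{eq:psi}
r\le\frac12\Bigl(\psi'-\frac\psi s\Bigr)^2\quad\text{a.e.},\qquad
\int_0^S\Bigl(r-\frac{\psi'^2}2\Bigr)ds=\hat a .
\end{equation}

The parameters are chosen in the following order. First, we take
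$\delta\in(0,1)$ with $\delta^2S<(\hat a-a)/2$, and $K\ge2S+1$ with
$c_\delta K>\int_0^SJ(r)\,ds+1$. Constants $C$ may depend on $\hat v$,
$S$ and $K$, but not on the later choices. Next, we take a small
$\eps>0$. We then take $\theta\in(0,1]$ such that
$\gamma(\theta)\le\eps\theta$ and such that $\theta$ is smaller than each
of the finitely many $\ell$ in the hypothesis. Finally, we fix a large
$m$ for which Lemma \ref{le:mom}(iv) applies to all the values of $r$ on
$[0,S)$.

Let $N=\lceil Kn/m\rceil$, $L=Nm$, $N_0=\lceil Sn/m\rceil$ and
$r_i=r(im/n)$. Let $z_i\in\Z^d$ be the integer part of $\psi(im/n)x$. For
$i<N_0$, let $A_i$ be the event that $X_{im,(i+1)m}\ge(r_i-\eps)m$ on
$(z_i+Q)\times(z_{i+1}+Q)$, and let $A=\bigcap_iA_i$. Then
\begin{equation}\label{eq:A}
\bP(A)\ge\exp\Bigl(-n\Bigl(\int_0^SJ(r)\,ds+\eps S+o(1)\Bigr)\Bigr).
\end{equation}
Let $\hat\bP=\bP(\cdot|A)$. The blocks of $m$ layers remain independent
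under $\hat\bP$. We claim that, with $\hat\bP$-probability tending to one
as $n\to\infty$, for all $|y|\le\delta L$,
\begin{align}
G_{0,L}(x,y)+|y|^2/(2L)&\ge n(\hat a-\delta^2S-C\eps),\label{eq:c1}\\
G_{0,L}(0,y)+|y|^2/(2L)&\le C\eps n.\label{eq:c2}
\end{align}

To prove \eqref{eq:c1}, we use the paths that pass through the cubes
$z_i+Q$, $i\le N_0$. Their kinetic cost in each block exceeds the
corresponding part of $n\int\psi'^2/2$ by at most $C\le\eps m$. By
\eqref{eq:psi}, on $A$, $G_{0,N_0m}(x,w)\ge n(\hat a-C\eps)$ for
$w\in Q=z_{N_0}+Q$. Also,
\[
G_{N_0m,L}(w,y)\ge-U^-_{N_0m,L}-\frac{|y|^2}{2(L-N_0m)}-O(1)
\ge-U^-_{N_0m,L}-\frac{|y|^2}{2L}-\delta^2Sn-O(1).
\]
The variable $U^-_{N_0m,L}$ is independent of $A$, so \eqref{eq:c1}
follows from \eqref{eq:U}.

To prove \eqref{eq:c2}, we first show that there exists $R$, which does
not depend on $n$, such that, for all $i<N$ and $u,w\in\Z^d$,
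\begin{equation}\label{eq:block}
\hat\E e^{\theta Y_i(u,w)}\le\exp\Bigl(\theta m\bigl(C\eps
+r_i1_{\{|u-z_i|\le R\}}\bigr)+\theta\eps\frac{|w-u|^2}{2m}\Bigr).
\end{equation}
By Lemma \ref{le:mom}(i), $\E e^{\theta M_m^+}\le e^{2\eps\theta m}$,
which settles the case $i\ge N_0$. Let $i<N_0$ and
$r_i\in\partial\gamma(\ell)$. By Jensen's inequality and parts (i) and
(iv) of Lemma \ref{le:mom},
\[
\hat\E e^{\theta Y_i(u,w)}\le
\bigl(\E e^{\ell M_m^+}/\bP(A_i)\bigr)^{\theta/\ell}
\le e^{\theta m(r_i+2\eps/\ell)}.
\]
This gives \eqref{eq:block} if $|u-z_i|\le R$ or
$\eps|w-u|^2\ge2m^2\max r$. In the remaining case, we apply the shear
which moves $z_i$ and $z_{i+1}$ to the origin. It turns $A_i$ into
$\{M_m^-\ge(r_i-\eps)m\}$ and $Y_i(u,w)$ into $Y_0(u',w')$, where
$|u'|>R$. The pair $(r_i,w'-u')$ ranges over a finite set which does not
depend on $n$. By condition 3, the conditional expectation tends to
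$\E e^{\theta M_m^+}$ as $|u'|\to\infty$. Thus \eqref{eq:block} holds if
$R$ is large.

We now sum \eqref{eq:cg} over $|u_N|\le\delta L+\sqrt d$ and use
\eqref{eq:block}. For large $m$, we have
\[
\frac{(|u|-\sqrt d)_+^2}{2m}\ge\frac{(1-\eps)|u|^2}{2m}-\eps m,\qquad
\sum_{u\in\Z^d}e^{-\theta\eps|u|^2/(2m)}\le e^{\theta\eps m}.
\]
Consequently,
\begin{equation}\label{eq:Theta}
\hat\E\exp\Bigl(\theta\sup_{|y|\le\delta L}X_{0,L}(0,y)\Bigr)
\le C\exp\bigl(\theta n(C\eps+\Theta_n)\bigr),
\end{equation}
where $n\Theta_n$ is the maximum of
\[
\sum_{i<N}mr_i1_{\{|u_i-z_i|\le R\}}
-(1-3\eps)\sum_{i<N}\frac{|u_{i+1}-u_i|^2}{2m}+\frac{|u_N|^2}{2L}
\]
over the sequences with $u_0=0$ and $|u_N|\le\delta L+\sqrt d$.

Take maximising sequences and interpolate linearly between the values
$u_i/n$ at times $im/n$. Since $\Theta_n\ge0$, the resulting curves are
bounded in $H^1$. Along a subsequence on which $\Theta_n$ tends to its
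upper limit, we may assume that $x/n\to e$ and that the curves converge
to some $\chi$, uniformly and weakly in $H^1[0,K]$. Then $\chi(0)=0$ and
$|\chi(K)|\le\delta K$. By Fatou's lemma and lower semicontinuity,
\[
\limsup_n\Theta_n\le\int_0^Kr1_{\{\chi=\psi e\}}ds
-\frac{1-3\eps}2\int_0^K|\chi'|^2ds+\frac{|\chi(K)|^2}{2K}.
\]
We have $\chi'=\psi'e$ a.e.\ on $\{\chi=\psi e\}$, and $|\chi(s)|^2/s\to0$
as $s\to0$. Hence, by \eqref{eq:psi},
\[
\frac12\int_0^K|\chi'|^2ds=\frac{|\chi(K)|^2}{2K}
+\frac12\int_0^K\Bigl|\chi'-\frac\chi s\Bigr|^2ds
\ge\frac{|\chi(K)|^2}{2K}+\int_0^Kr1_{\{\chi=\psi e\}}ds .
\]
It follows that $\limsup_n\Theta_n\le C\eps$, and \eqref{eq:Theta}
implies \eqref{eq:c2}.

If $\pi_0(|p_L|>\delta)\le1/4$, then
\[
h_T(0)\le1+\oint_{|y|\le\delta L}\bigl(G_{0,L}(0,y)+H_L(y)\bigr)dy
\le1+h_T(x)-\inf_{|y|\le\delta L}\bigl(G_{0,L}(x,y)-G_{0,L}(0,y)\bigr).
\]
Together with \eqref{eq:c1} and \eqref{eq:c2}, this gives $B\ge an$,
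provided $\eps$ is small and $n$ is large. By Lemma \ref{le:forget},
$\underline P(a,x)\ge\bP(A)/2-e^{-c_\delta L}$. By \eqref{eq:A} and the
choice of $K$, the last term is negligible. We conclude by letting
$\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
If $\gamma\equiv0$, we take $\ell_i=\lambda$ in Lemma \ref{le:upper}.
Then $\Psi\le0$. Letting $K$ and $\lambda$ tend to infinity, with
$2\delta<a$, shows that the limits equal $-\infty$.

Let $\gamma\not\equiv0$. We write $a=v_1+\Lambda(\lambda)/\lambda$ as in
\eqref{eq:par}, so that $I(a)=\lambda v_1$, and put $s_1=1/v_1$. The
pairs $(\ell,v)\in(0,\infty)^2$ with $v^2/2\in\partial\gamma(\ell)$ form
a monotone curve, along which $\ell v$ increases from $0$ to $\infty$.
For $s\ge s_1$, let $(\ell(s),v(s))$ be the point of the curve such that
\begin{equation}\label{eq:opt}
\ell(s)v(s)=\lambda/s .
\end{equation}
For $s<s_1$, let $(\ell(s),v(s))=(\lambda,v_1)$. Both functions are
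nonincreasing and, by \eqref{eq:opt}, locally Lipschitz. As $s\to\infty$,
$v(s)\to0$ and $\ell(s)$ tends to the greatest zero of $\gamma$. Let
$r(s)=v(s)^2/2$. For $s>s_1$, we have $ds/s=-d\ell/\ell-dv/v$ and
$dJ(r)=\ell v\,dv=(\lambda/s)\,dv$. Since $J(r(s))\to0$, it follows that
\begin{equation}\label{eq:two}
\int_{s_1}^\infty v(s)\frac{ds}s=\frac{\Lambda(\lambda)}\lambda+v_1=a,
\qquad
\int_0^\infty J(r(s))\,ds=-\lambda\int_{s_1}^\infty dv(s)=I(a).
\end{equation}

For the upper bound, we take $\ell_i=\ell(s_i)$ in Lemma \ref{le:upper}
and refine the partition of $[s_1,K]$. As the integrand in $\Psi$ is
nonnegative, the limit of $\Psi$ does not exceed
\begin{equation}\label{eq:Psi}
s_1\gamma(\lambda)-\frac\lambda{2s_1}+\int_{s_1}^\infty
\Bigl(\gamma(\ell(s))+\frac{\lambda^2}{2\ell(s)s^2}\Bigr)ds .
\end{equation}
By \eqref{eq:opt} and the equality $\gamma(\ell)=\ell r-J(r)$, the
integrand equals $\lambda v(s)/s-J(r(s))$. The first two terms add up to
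$-s_1J(r(s_1))$. By \eqref{eq:two}, the expression \eqref{eq:Psi} equals
$\lambda a-I(a)$. Letting $K\to\infty$ and then $\delta\to0$ gives
$\limsup n^{-1}\log\overline P(a,x)\le-I(a)$.

For the lower bound, let $\hat v=v_1$ on $[0,s_1)$. On each interval of a
partition of $[s_1,S)$, let $\hat v$ be the value of $v$ at the right
endpoint. By \eqref{eq:two}, $\int_0^SJ(\hat v^2/2)\,ds\le I(a)$, and
$\hat a$ can be made arbitrarily close to $a$. By Lemma \ref{le:lower},
$\liminf n^{-1}\log\underline P(a',x)\ge-I(a)$ whenever $0<a'<a$. Since
$I$ is continuous, we may replace $I(a)$ with $I(a')$.

All the estimates are uniform in $\varphi$, because so is Lemma
\ref{le:forget}. The assertion about $h_T(0)-h_T(x)$ therefore follows on
translating the origin to $x$. If $\varphi$ is stationary, the
probabilities do not depend on $T$. The asymptotics of the two tails give
the upper bound for closed sets. The lower bound for open sets follows on
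subtracting tail probabilities, as $I$ is even and is either strictly
increasing on $[0,\infty)$ or infinite away from zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co}]
The functions $I$ and $\Lambda$ are convex conjugates, and $\Lambda$ has
the same zeros on $[0,\infty)$ as $\gamma$. This gives the first
assertion and (a). By convex duality, $I(a)\sim a^2/(2\sigma^2)$ is
equivalent to $\Lambda(\lambda)\sim\sigma^2\lambda^2/2$. As $\gamma'$ is
monotone, the latter is equivalent to
$\sqrt{2\gamma'(\lambda)}\sim\sigma^2\lambda/2$, which gives (b). For
equation \eqref{eq:kpz}, Lemma \ref{le:kpz} and convexity imply that
$\gamma'(\lambda)\sim\|\rho\|_2^2\lambda$ as $\lambda\to\infty$. Hence
$\Lambda(\lambda)\sim2\sqrt2\|\rho\|_2\lambda^{3/2}$, and (c) follows.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Lemma \ref{le:mom}]
Let $W_m=\inf_{Q\times Q}G_{0,m}$, so that $W_m\le M_m^-\le W_m+d/2$. As
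$Q$ has unit volume, $W_{m+m'}$ is at least $W_m$ plus an independent
copy of $W_{m'}$.

\emph{Existence and part (i).} Let $G'\ge G$ be defined as $G$, with the
quadratic cost halved. Decomposing paths by the unit cube visited at each
step and applying Minkowski's inequality gives, for $\lambda\ge1$,
\begin{equation}\label{eq:crude}
\E\exp\Bigl(\lambda\sup_{Q\times Q}G'_{0,m}\Bigr)\le e^{C_\lambda m}.
\end{equation}
By superadditivity, $\E W_m/m$ and $m^{-1}\log\E e^{\lambda W_m}$, for
$\lambda\ge0$, converge to their suprema, which are finite. We denote the
limits by $g$ and $\gamma(\lambda)+\lambda g$, and normalise $g$ to zero.
Then $\gamma$ is convex, $\gamma(0)=0$, and $\gamma\ge0$ by Jensen's
inequality. So $\gamma$ is continuous and nondecreasing.

The variables $\zeta_i=\sup_{x,y}(|\xi_i(x,y)|-|x|-|y|)$ are nonnegative
and have all exponential moments. Let $x,x'\in Q$ and $z\in\R^d$.
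Restricting the middle point in $G_{0,2}(x',z)$ to $z/2+Q$ gives
\[
G_{1,2}(x,z)-G_{0,2}(x',z)\le\zeta_0+2\zeta_1+C(1+|z|)-|z|^2/4
\le\zeta_0+2\zeta_1+C .
\]
The same argument applies at the other end of a path. Hence, for $m\ge3$,
\begin{equation}\label{eq:harn}
\sup_{Q\times Q}X_{1,m+1}\le W_{m+2}
+2(\zeta_0+\zeta_1+\zeta_m+\zeta_{m+1})+C .
\end{equation}
By H\"older's inequality, for $p>1$,
\begin{equation}\label{eq:hold}
\E e^{\lambda M_m^+}\le C\bigl(\E e^{p\lambda W_{m+2}}\bigr)^{1/p}
\le Ce^{(m+2)\gamma(p\lambda)/p},
\end{equation}
where $C$ depends only on $p$ and on an upper bound for $\lambda$.
Letting $p\downarrow1$ proves (i). Since $W_m\le G_{0,m}(0,0)\le M_m^+$,
it also follows from \eqref{eq:harn} and (i) that $g$ and $\gamma$ are
the limits defined in Section 2.

\emph{Part (ii).} Fix integers $b$ and $N$ and a coordinate vector $e_1$.
Let $W_i^l$ be the infimum of $G_{1+ib,1+(i+1)b}$ over
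$(le_1+Q)\times(le_1+Q)$, and let $V_i=N^{-1}\sum_{l=1}^NW_i^l$. Consider
the paths that move to $le_1+Q$ in the first step, revisit this cube
every $b$ steps, and return to $Q$ in the last $b$ or fewer steps.
Averaging the resulting lower bounds over $l$ gives
\[
W_m\ge\sum_{0\le i<\lfloor(m-2)/b\rfloor}V_i-\zeta .
\]
Here the $V_i$ are i.i.d., and $\zeta$ is independent of them and has
exponential moments of each order bounded in $m$. Hence the upper limit
in (ii) is at most $b^{-1}\log\E e^{-\lambda V_0}$. As $N\to\infty$,
$V_0\to\E W_b$ in probability by condition 3, and $e^{-\lambda V_0}$ is
bounded in $L^2$ by Jensen's inequality. So the upper limit is at most
$-\lambda\E W_b/b$, which tends to zero as $b\to\infty$.

\emph{Part (iii).} Let $m$ be large and $\lambda=m^{-1/2}$. Let
$\tilde W_m\le W_m$ be defined as $W_m$, using only the paths that stay
in the ball of radius $m^2$ about the origin. Its mean $\mu_m$ satisfies
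$-Cm\le\mu_m\le0$. Let $\xi_i^*$ be the supremum of $|\xi_i|$ over pairs
of points in the ball. Then $\E e^{\xi_i^*}\le Cm^{4d}$, so
$\E\exp(\xi_i^*/(C\log m))\le e$. When the layers are revealed one at a
time, the martingale differences of $\tilde W_m$ are bounded in absolute
value by $\xi_i^*+\E\xi_i^*$. The inequality
$e^t\le1+t+t^2e^{|t|}$ therefore gives
\begin{equation}\label{eq:conc}
\log\E e^{t(\tilde W_m-\mu_m)}\le Ct^2m\log^2m\le C\log^2m,\qquad
|t|\le2\lambda .
\end{equation}
A path from $Q$ that leaves the ball has quadratic cost at least $cm^3$.
Hence $e^{W_m}\le e^{\tilde W_m}+\exp(\sup_{Q\times Q}G'_{0,m}-cm^3)$. By
\eqref{eq:crude}, \eqref{eq:conc} and Jensen's inequality,
\[
\log\E e^{2\lambda W_m}\le2\lambda\mu_m+C\log^2m .
\]
We take expectations in \eqref{eq:cg}, with $\theta=\lambda$ and block
length $m-2$, and let $N\to\infty$. By the first inequality in
\eqref{eq:hold} with $p=2$,
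\[
0\le(m-2)\gamma(\lambda)\le\log\E e^{\lambda M^+_{m-2}}+C\log m
\le\lambda\mu_m+C\log^2m .
\]
This has two consequences. First,
$\gamma(m^{-1/2})\le Cm^{-1}\log^2m$. By monotonicity,
$\gamma(t)\le Ct^{3/2}$ for small $t$, and the bound for $M_m^+$ follows
from \eqref{eq:hold}. Second, $-\lambda\mu_m\le C\log^2m$. By
\eqref{eq:conc} and Jensen's inequality,
$\log\E e^{-tW_m}\le C\log^2m$ for $0<t\le m^{-1/2}$. Given a small $t$,
we split any $m\ge t^{-2}$ into at most $4t^2m$ blocks with lengths
between $t^{-2}/4$ and $t^{-2}$. Superadditivity gives
\[
\log\E e^{-tW_m}\le Ct^2m\log^2(1/t)\le Ct^{3/2}m .
\]

\emph{Part (iv).} The convex functions
$\gamma_b(\lambda)=b^{-1}\log\E e^{\lambda W_b}$ converge pointwise to
the continuous function $\gamma$, hence uniformly on $[0,\ell+1]$. For
large $b$, the slope of $\gamma_b$ to the right of $\ell+1$ is at least
$\gamma_b(\ell+1)-\gamma_b(\ell)>r-\eps$. Thus, for large $b$,
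\[
\sup_{\lambda\ge0}\bigl(\lambda(r-\eps)-\gamma_b(\lambda)\bigr)
\le J(r)+\eps/2 .
\]
The variable $M^-_{Nb}$ is at least a sum of $N$ independent copies of
$W_b$. The assertion follows from Cram\'er's theorem for half-lines, see
\cite[Corollary 2.2.19]{DZ}.
\end{proof}

\begin{lemma}\label{le:kpz}
At integer times, the Hopf--Cole solution of \eqref{eq:kpz} is
distributed as \eqref{eq:h}, with $\kappa=1$ and with layers that satisfy
conditions 1--3. Furthermore,
$\gamma(\lambda)\sim\|\rho\|_2^2\lambda^2/2$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
By the Feynman--Kac formula, see \cite{BC}, up to an additive constant,
\[
\xi_0(x,y)=\log E_\beta e^{Z_\beta(x,y)},\qquad
Z_\beta(x,y)=\int_0^1\!\!\int\rho\bigl((1-t)x+ty+\beta_t-z\bigr)
W(dt\,dz),
\]
where $E_\beta$ is the expectation over a standard Brownian bridge
$\beta$. The other layers are built in the same way from disjoint time
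intervals. For fixed $\beta$, the field $Z_\beta$ is smooth and Gaussian,
and its law does not depend on $\beta$. By Fernique's theorem,
$Z_\beta^*=\sup_{Q\times Q}|Z_\beta|$ has all exponential moments. By
Jensen's inequality,
$\exp(\lambda\sup_{Q\times Q}|\xi_0|)\le E_\beta e^{\lambda Z_\beta^*}$
for $\lambda\ge1$, which gives condition 2. Continuity follows by
dominated convergence. Condition 1 holds because the map
$(t,z)\mapsto(t,z+(1-t)u+tw)$ preserves white noise. Condition 3 holds
because $\xi_0$ is a translation equivariant function of white noise.

For an integer $k$ and independent Brownian bridges
$\beta^1,\ldots,\beta^k$ on $[0,m]$,
\[
\E e^{kG_{0,m}(0,0)}=e^{O(km)}\,E\exp\Bigl(\frac12\sum_{i,j=1}^k
\int_0^m(\rho*\rho)(\beta^i_t-\beta^j_t)\,dt\Bigr).
\]
We have $\rho*\rho\le(\rho*\rho)(0)=\|\rho\|_2^2$, and all the bridges
stay in the ball of radius $\eps$ with probability at least
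$e^{-C_\eps km}$. Hence $\gamma(k)/k^2\to\|\rho\|_2^2/2$. Monotonicity
extends this to real arguments.
\end{proof}

\end{document}
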